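\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pa}{\mathsf a}
\newcommand{\pb}{\mathsf b}
\newcommand{\pc}{\mathsf c}
\newcommand{\pp}{\mathsf p}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bg}{\mathbf g}
\newcommand{\bff}{\mathbf f}
\newcommand{\bt}{\mathbf t}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\let\eps\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title{Derivation of the Linearized Euler Equations from the Deterministic Dynamics of Hard Spheres at Fixed Density in a Dispersing Channel}
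\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider identical hard spheres in a long three-dimensional channel whose cross-section is a Sinai billiard table. The diameter and the density are small but fixed, and the dynamics contains no noise. We prove the Boltzmann--Gibbs principle for this gas and deduce that the equilibrium fluctuations of mass, axial momentum and energy solve the linearized Euler equations in the hyperbolic scaling limit. The proof has two parts. A shadowing argument shows that a polynomially small noise can be added without changing the time correlations. A control argument then shows that an observable which is insensitive to the flow and to this noise is also insensitive to all local rearrangements of the gas that respect the conservation laws.
\end{abstract}

\section{Introduction}

Small disturbances of a gas in equilibrium are expected to split into sound waves and a heat mode at rest. For a Newtonian particle system this means that the fluctuation fields of the conserved quantities should obey the linearized Euler equations on large scales, see \cite[Part I, Chapter 7]{Spohn}. The missing step in the derivation is the Boltzmann--Gibbs principle \cite{BR}: after time averaging, every local observable may be replaced by a linear combination of mass, momentum and energy. This requires in particular that the system has no further extensive conserved quantity.

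Rigorous results are mainly of three kinds. One can add a conservative noise that is strong on the macroscopic time scale, as in the work of Olla, Varadhan and Yau \cite{OVY}; see \cite{OX} for equilibrium fluctuations. One can send the volume fraction to zero and pass through the Boltzmann equation, as done for fluctuations in \cite{BGS,BGSS} and for the nonlinear fluid equations by Deng, Hani and Ma \cite{DHM}. Finally, one can treat integrable systems such as hard rods \cite{BW}, which have infinitely many conservation laws. For general one-dimensional systems, Doyon \cite{Doyon} obtains linearized Euler equations on an abstract space of conserved quantities, without determining this space.

In this article we derive the system
\begin{equation}\label{euler}
\partial_t\xi+\mathsf A\,\partial_x\xi=0,\qquad
\mathsf A=\begin{pmatrix}0&1&0\\ \partial_\rho P&0&\partial_eP\\ 0&(e+P)/\rho&0\end{pmatrix},
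\end{equation}
from the deterministic motion of identical hard spheres at a fixed positive density. Here $P(\rho,e)$ is the thermodynamic pressure of the interacting gas. The spheres move along a periodic bundle of convex rods, and the only parameter that tends to a limit is the length $L$ of the channel. To our knowledge this is the first derivation of \eqref{euler} for hard spheres at fixed density without noise.

Our first step is to show that a noise of size $L^{-C_0}$ does not affect equilibrium correlations up to time $L^2$. The idea comes from shadowing and stochastic stability in hyperbolic dynamics \cite{Bowen,Kifer}. In place of uniform hyperbolicity we use only the monotone quadratic form of semi-dispersing billiards \cite{SC,Woj}. Such a noise is far too weak to thermalize the gas directly. However, the walls amplify it for a fast sphere that is temporarily isolated, by the exponential mixing theorem of Baladi, Demers and Liverani \cite{BDL}. The difficulty is that such spheres are rare, and a hidden conservation law might simply not involve them. We therefore construct a special arrangement of fewer than $\log L$ spheres, on which the amplified noise acts freely and which can be moved through a typical configuration by absorbing and releasing spheres. It plays the role of the mobile cluster in kinetically constrained lattice gases \cite{BT,GLT}. The cost of using it is $L^{o(1)}$, against a gain of a power of $L$.

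The rest of this section describes the model, and Section~\ref{sec:main} states the results. In Sections~\ref{sec:BG} and~\ref{sec:euler} we deduce the Boltzmann--Gibbs principle and \eqref{euler} from two auxiliary theorems. These are proved in Sections~\ref{sec:shadow} and~\ref{sec:rigid}. The Appendix lists the known facts that we use.

\subsection{Description of the microscopic dynamics}

Fix a Sinai table of finite horizon. This is the flat two-torus minus finitely many disjoint closed convex scatterers with smooth boundaries of positive curvature, such that every straight line meets the interior of a scatterer. Let $\Omega$ be this table dilated by the factor $1/\eps$, and let $\T_L=\R/L\Z$.

We consider spheres of mass and diameter one, with centres $(x_i,q_i)\in\T_L\times\Omega$ and velocities $v_i=(u_i,w_i)\in\R\times\R^2$. We call $x,u$ the \emph{axial} and $q,w$ the \emph{transverse} variables. The spheres move freely, collide elastically, and are reflected specularly when $q_i\in\partial\Omega$. Thus $\eps$ is the diameter relative to the cross-section. The flow $\Phi_t$ is defined almost everywhere \cite{Alex}. It preserves the measures
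\[
\lambda=\sum_{N\ge0}\frac{z^N}{N!}\prod_{i=1}^N\frac{e^{-|v_i|^2/2}}{(2\pi)^{3/2}}\,\dd x_i\,\dd q_i\,\dd v_i,\qquad \mu=\lambda/\Xi_L,
\]
on non-overlapping configurations, where $\Xi_L$ makes $\mu$ a probability measure. By scaling there is no loss in taking the temperature equal to one. Set $\Theta(z)=\lim L^{-1}\log\Xi_L$. The number and the energy per unit length are $\rho=z\Theta'(z)$ and $e=3\rho/2$. At a general temperature the pressure, understood as a force on the cross-section, is $P(\rho,e)=\frac{2e}{3\rho}\Theta(z(\rho))$.

\subsection{Fluctuation fields}

Let $(\chi_0,\chi_1,\chi_2)(v)=(1,u,|v|^2/2)$. Fix $k\in\Z\setminus\{0\}$, put $\varphi(x)=e^{2\pi\mathrm ikx/L}$, and define
\[
\xi^\alpha=L^{-1/2}\sum_i\varphi(x_i)\chi_\alpha(v_i),\qquad \xi(t)=(\xi^0,\xi^1,\xi^2)\circ\Phi_{Lt}.
\]
A \emph{local function} $g$ of range $r$ is a function of the spheres with $|x_i|\le r$ which does not depend on $L$ and grows at most polynomially in their velocities. We write $g_y$ for its translate to $y\in\T_L$, and set
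\[
\cX(g)=L^{-1/2}\int_{\T_L}\varphi(y)\,g_y\,\dd y .
\]
The orthogonal projection in $L^2(\mu)$ onto the span of $\xi^0,\xi^1,\xi^2$ is denoted by $\Pi$.

The \emph{totals} of a group of spheres at time $t$ are
\[
S=(S^0,S^1,S^2,S^3)=\sum_i\big(1,\ u_i,\ |v_i|^2/2,\ x_i-tu_i\big).
\]
They are constant as long as the group meets no other sphere. For an interval $\Lambda$, we write $S_\Lambda$ for the totals at time zero of the spheres with $x_i\in\Lambda$. We write $\E_\Lambda$ for the conditional expectation given $S_\Lambda$ and the configuration outside $\Lambda$.

\subsection{An auxiliary noise}

The following noise is used only in the proofs. Let $\delta=L^{-C_0}$. The random \emph{kick} $\kappa_i$ translates $q_i$ by a uniform vector in $[-\delta,\delta]^2$ and rotates $w_i$ by a uniform angle in $[-\delta,\delta]$. It is rejected if the resulting configuration is forbidden. Kicks are reversible with respect to $\mu$. Hence
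\[
\cN F=\sum_i\E_{\rm kick}(F-F\circ\kappa_i)
\]
is a non-negative self-adjoint operator, and $\mathsf K=e^{-\cN}$ is a symmetric Markov operator. The \emph{noisy process} follows $\Phi_t$ and jumps according to $\mathsf K$ at the times of a Poisson process of rate one.

\subsection{Additional notation}

Norms and scalar products without a subscript are those of $L^2(\mu)$. The constants $c,C>0$ may depend on the table, on $\eps$, $z$, $k$ and on fixed local functions, but not on $L$. We always take $L$ large and write $R=\log L$. The \emph{line} of a sphere between collisions with other spheres is the affine function $t\mapsto x_i(t)$. The walls do not change it. Two spheres at axial distance larger than one cannot touch.

\section{Formulation of the main results}\label{sec:main}

For every table there is $\eps_0>0$, and for every $\eps\le\eps_0$ there is $z_0>0$, such that the following theorems hold for each fixed $z\in(0,z_0]$.

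\begin{theorem}[Boltzmann--Gibbs principle]\label{thm:BG}
For every local function $g$ and every $t>0$,
\[
\lim_{L\to\infty}\Big\|\int_0^t\big(\cX(g)-\Pi\cX(g)\big)\circ\Phi_{Ls}\,\dd s\Big\|=0 .
\]
\end{theorem}

Applying this to the currents gives the hydrodynamic statement.

\begin{theorem}[Linearized Euler equations]\label{thm:euler}
For every $t\in\R$,
\[
\lim_{L\to\infty}\big\|\xi(t)-e^{2\pi\mathrm ikt\mathsf A}\,\xi(0)\big\|=0 .
\]
\end{theorem}

\begin{remark}[Sound waves]
The eigenvalues of $\mathsf A$ are $0$ and $\pm(\partial_\rho P+\rho^{-1}(e+P)\partial_eP)^{1/2}$. Together with the static central limit theorem, Theorem~\ref{thm:euler} shows that the Fourier modes converge, in finite-dimensional distributions, to those of the stationary Gaussian solution of \eqref{euler}.
\end{remark}

\begin{remark}[Scope]
The spheres pass each other freely and undergo genuinely three-dimensional collisions, but only one direction is macroscopic. Both this fact and the dispersing walls are used in Section~\ref{sec:rigid}. We make no claim about a gas that is macroscopic in all three directions, or about the nonlinear Euler equations.
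\end{remark}

Theorem~\ref{thm:BG} rests on the next two results. The first one fixes $C_0$.

\begin{theorem}[Stochastic stability]\label{thm:shadow}
If $C_0$ is large enough, then for every $t\in[1,L^2]$ the stationary noisy process $Z$ and the stationary deterministic process $Z'$ can be coupled so that $|Z_0-Z_0'|+|Z_t-Z_t'|\le L^{-20}$ with probability at least $1-L^{-20}$.
\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $F=F_L$ be functions of mean zero such that, for all $t$,
\begin{equation}\label{slow}
\|F\|\le C,\qquad \|F\|_{L^4}\le L^C,\qquad \langle F,\cN F\rangle\le C/L,\qquad \|F\circ\Phi_t-F\|\le C(1+|t|)L^{-1/2}.
\end{equation}
Let $\Lambda=[0,l]$ be fixed, and let $h$ be a bounded function of the spheres in $[-1,l+1]$ with $\E_\Lambda h=0$. Then $\langle F,\cX(h)\rangle\to0$.
\end{theorem}

\section{Argument for Theorem \ref{thm:BG}}\label{sec:BG}

We need a form of the equivalence of ensembles which includes the first moment $S^3$. The passage from the integral to the local limit theorem follows \cite{DT}.

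\begin{lemma}\label{lem:ens}
Let $g$ be a bounded real local function of range $r$, let $\Lambda=[0,l]$, and put $G_l=\int_r^{l-r}g_y\,\dd y$. There are constants $c_\alpha$ such that
\[
\lim_{l\to\infty}\limsup_{L\to\infty}\ l^{-1}\Var\Big(\E_\Lambda G_l-\sum_{\alpha\le2}c_\alpha S^\alpha_\Lambda\Big)=0 .
\]
\end{lemma}

\begin{proof}
Measure positions from the centre of $\Lambda$, and let $\hat S$ be the centred and normalized vector $S_\Lambda$. By (A2), $l^{-1/2}(G_l-\E G_l)$ and $\hat S$ are asymptotically jointly Gaussian, uniformly in the configuration outside $\Lambda$. In the limit $\hat S^3$ is uncorrelated with the other variables, because its weight $x$ has mean zero on $\Lambda$. We can therefore choose $c_\alpha$ so that $\hat G$, the centred version of $l^{-1/2}(G_l-\sum c_\alpha S_\Lambda^\alpha)$, is asymptotically independent of $\hat S$. Since $\hat G$ is bounded in $L^4$, it suffices to show that $\E[\hat Gf(\hat S)]\to0$ uniformly over measurable $|f|\le1$ and over the outside configuration.

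Let $\Lambda'\subset\Lambda$ be the concentric interval of length $\gamma l$, with $\gamma$ small and fixed. Dropping from $\hat G$ the terms that involve $\Lambda'$ costs $O(\sqrt\gamma)$ in $L^2$. Condition on the configuration outside $\Lambda'$, and cut $\Lambda'$ into cells of length three. Except with probability $e^{-cl}$, nine tenths of the cells have empty outer thirds. Given everything else, the contents of the middle thirds of these cells are independent. Each is empty with positive probability, and with positive probability it is one Maxwellian sphere with uniform position. So the conditional characteristic function of $S_{\Lambda'}$ at $\theta\in[-\pi,\pi]\times\R^3$ has modulus at most
\[
\exp\big(-cl\min\{1,\ \theta_0^2+\theta_1^2+\theta_2^2+l^2\theta_3^2\}\big).
\]
If we also reveal which are the first ten of these cells that contain exactly one sphere, we gain a factor that is integrable in $\theta$. By Fourier inversion and the central limit theorem, the law of $S_{\Lambda'}$ is close in total variation to a non-degenerate Gaussian law, discretized in the first coordinate. Averaging over $\Lambda'$ thus replaces $f$, up to $o(1)$, by a function of the remaining part of $\hat S$ with Lipschitz constant $C(\gamma)$. By the central limit theorem again, this function is asymptotically uncorrelated with the remaining part of $\hat G$. Now let $\gamma\to0$.
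\end{proof}

\subsection{Proof of Theorem \ref{thm:BG}}

By (A1) and \eqref{cov} we may assume that $g$ is real, bounded, and Lipschitz in the coordinates of the spheres. Put $B=(1-\Pi)\cX(g)$.

\step{Step 1: The noisy resolvent.}
Let $\mathsf P_t$ be the semigroup of the noisy process and $\mathcal A$ the skew-adjoint generator of $\Phi_t$. The function $G=\int_0^\infty e^{-t}\mathsf P_{Lt}B\,\dd t$ solves $G-L(\mathcal A+\mathsf K-1)G=B$. Therefore
\[
\|G\|^2+L\langle G,(1-\mathsf K)G\rangle=\operatorname{Re}\langle G,B\rangle\le C .
\]
Since $0\le\mathsf K\le1$, we obtain $\|(1-\mathsf K)G\|\le CL^{-1/2}$, and then the equation gives $\|\mathcal AG\|\le CL^{-1/2}$. Put $F=\mathsf KG$. The inequality $xe^{-2x}\le1-e^{-x}$ yields $\langle F,\cN F\rangle\le C/L$. Also $\|F\|_{L^4}\le\|B\|_{L^4}\le L$. So $F$ satisfies \eqref{slow}, and $\|F-G\|\to0$.

\step{Step 2: The resolvent is asymptotically orthogonal to $B$.}
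Let $h=G_l-\E_\Lambda G_l$. Translating a local function multiplies its field by a phase, so $l^{-1}\cX(G_l)=(1+O(r/l+l/L))\cX(g)$. For $\alpha\le2$ the field $\cX(S^\alpha_\Lambda)$ is a multiple of $\xi^\alpha$. Lemma~\ref{lem:ens} and \eqref{cov} give
\[
\lim_{l\to\infty}\limsup_{L\to\infty}\|B-l^{-1}(1-\Pi)\cX(h)\|=0 .
\]
For fixed $l$ we have $\Pi\cX(h)\to0$, because $\E_\Lambda h=0$ and $\varphi$ is constant on $\Lambda$ up to $O(l/L)$. By Theorem~\ref{thm:rigid}, $\langle F,\cX(h)\rangle\to0$. Hence $\langle G,B\rangle\to0$.

\step{Step 3: Removal of the noise.}
Outside an event of probability $e^{-cL}$, there are at most $L$ spheres and the energy is at most $L^2$. There $B$ has Lipschitz constant at most $L^2$. Theorem~\ref{thm:shadow} thus gives $|\langle\mathsf P_tB,B\rangle-\langle B\circ\Phi_t,B\rangle|\le L^{-1}$ for $1\le t\le L^2$. If $\sigma_B$ is the spectral measure of $B$ for the flow, it follows that
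\[
\int\frac{\sigma_B(\dd\omega)}{1+L^2\omega^2}=\operatorname{Re}\int_0^\infty e^{-t}\langle B\circ\Phi_{Lt},B\rangle\,\dd t\longrightarrow0 .
\]
The squared norm in Theorem~\ref{thm:BG} equals $\int|e^{\mathrm iLt\omega}-1|^2(L\omega)^{-2}\sigma_B(\dd\omega)$, which is at most $C(t)$ times the left-hand side. \qed

\section{Argument for Theorem \ref{thm:euler}}\label{sec:euler}

\step{Step 1: The currents are almost local.}
Let $\cJ^\alpha_y$ be the net amount of $\chi_\alpha$ that crosses the section $x=y$ during the time interval $[0,1]$, by transport or by collisions. Then
\begin{equation}\label{cont}
L(\xi^\alpha\circ\Phi_1-\xi^\alpha)=2\pi\mathrm ik\,\cX(\cJ^\alpha).
\end{equation}
We use the cluster structure of one-dimensional dynamics \cite{Sinai}. For large $r\le L/8$ put $b=(\log r)^{3/4}$. Consider the event that each of $[y-r,y-r/2]$ and $[y+r/2,y+r]$ initially contains an empty interval of length $b$, and that
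\[
\int_0^1\sum_{|x_i-y|\le2r}(|u_i|-b/10)_+\,\dd t\le1 .
\]
By (A1), stationarity and Markov's inequality, this event fails with probability $O(r^{-100})$. When it holds, the spheres between the two nearest such gaps evolve on their own.

Define $\cJ^{\alpha,r}_y$ from this isolated evolution, and as zero if a gap is missing. It is the change in the amount of $\chi_\alpha$ to the right of $y$, so it is a local function bounded by $C\sum_{|x_i-y|\le r}(1+|v_i|^2)$. It equals $\cJ^\alpha_y$ on the above event. Hence $\|\cJ^{\alpha,r'}-\cJ^{\alpha,r}\|\le Cr^{-20}$ for $r\le r'\le2r$. For $r=L/8$ the event holds for all $y$ at once with probability $1-O(L^{-50})$, and the left-hand side of \eqref{cont} has $L^4$-norm at most $L^2$. Summing over dyadic scales with \eqref{cov} gives
\[
\lim_{r\to\infty}\limsup_{L\to\infty}\|\cX(\cJ^\alpha)-\cX(\cJ^{\alpha,r})\|=0 .
\]
So Theorem~\ref{thm:BG} applies to $\cJ^\alpha$. The same bounds show that $\|\xi^\alpha\circ\Phi_s-\xi^\alpha\|\le C/L$ for $|s|\le1$.

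\step{Step 2: Identification of the projection.}
This is the usual computation \cite[Part I, Chapter 7]{Spohn}. The estimates of Step 1 are locally uniform when the activity, the temperature and the mean axial velocity $\bar u$ are varied, and they define $\cJ^\alpha$ in infinite volume. Covariances with the conserved quantities are derivatives with respect to the conjugate parameters. Hence $\Pi\cX(\cJ^\alpha)=\sum_\beta\tilde{\mathsf A}_{\alpha\beta}\xi^\beta+o(1)$, where $\tilde{\mathsf A}$ is the Jacobian of the mean currents with respect to the three densities.

By Galilean invariance and reflection symmetry, the mean currents are $\rho\bar u$, $\rho\bar u^2+\tilde P$ and $(e+\tilde P)\bar u$. Here $\tilde P$ is the momentum current at rest, which by scaling is proportional to the temperature. Since $\Phi_1$ preserves scalar products, \eqref{cont} gives $\langle\cX(\cJ^1),\xi^0\rangle-\langle\xi^1,\cX(\cJ^0)\rangle\to0$. At temperature one this reads $z\partial_z\tilde P=\rho$. As $\tilde P\to0$ for $z\to0$, we find $\tilde P=P$ and $\tilde{\mathsf A}=\mathsf A$.

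\step{Step 3: Conclusion.}
Integrating \eqref{cont} along the flow and using Theorem~\ref{thm:BG}, we obtain
\[
\xi(t)=\xi(0)+2\pi\mathrm ik\,\mathsf A\int_0^t\xi(s)\,\dd s+o(1)\quad\text{in }L^2(\mu),
\]
with an error that is bounded locally uniformly in $t$. Gr\"onwall's inequality finishes the proof for $t>0$. Negative times follow by stationarity. \qed

\section{Proof of Theorem \ref{thm:shadow}}\label{sec:shadow}

We condition on the number $N$ of spheres, on the jump times, and on the labels of the attempted kicks. Up to probability $e^{-cL}$, we have $N\le L$, the energy is at most $L^2$, and there are at most $L^4$ jumps and attempts. The state $Z=(X,V)$ performs a billiard motion in dimension $3N$ outside convex obstacles, one for each pair of spheres and one for each sphere and scatterer. We call the distances from $X$ to these obstacles the \emph{gaps}. In this section, exponents $C$ do not depend on $C_0$.

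\step{Step 1: Staying away from singularities.}
Choose times $0=t_0<\dots<t_m=t$ which include all jump times, with steps at most $L^{-40}$ and $m\le2L^{42}$. We require the following at every $t_j$, before and after the kicks:
\begin{itemize}
\item at most one gap is smaller than $10L^{-39}$;
\item such a gap has time derivative of modulus at least $L^{-30}$;
\item all gaps are at least $L^{-70}$.
\end{itemize}
By stationarity and (A1), these conditions fail at a given time with probability at most $CL^{-76}$, $CL^{-68}$ and $CL^{-69}$, respectively. So they hold at all $t_j$ with probability $1-O(L^{-26})$. We call such a path \emph{regular}.

Along a regular path no kick is rejected. Each step contains at most one reflection, and this reflection is transversal, since the second time derivative of a small gap is $O(L^2)$. Consequently the step map $\Phi^j=\Phi_{t_{j+1}-t_j}$ is smooth on a ball of radius $L^{-C}$ around $Z_{t_j}$, with $C^2$-norm at most $L^C$.

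\step{Step 2: The linearized boundary value problem.}
Along a regular path consider
\[
\mathcal F(Z_0,\dots,Z_m)=\big(X_0,\ X_m,\ (Z_{j+1}-\Phi^j(Z_j))_{j<m}\big),
\]
a map between spaces of equal dimension. We claim that $\|(D\mathcal F)^{-1}\|\le L^C$.

Let $(\dot X,\dot V)$ be a tangent vector whose image has norm $f$, and let $a=\max_j|\dot Z_j|$. In free flight $\dot X\cdot\dot V$ increases at rate $|\dot V|^2$. At a reflection, $(\dot X,\dot V)$ becomes $(\mathsf R\dot X,\mathsf R\dot V+\mathsf B\mathsf R\dot X)$, where $\mathsf R$ is orthogonal and $\mathsf B\ge0$ by convexity \cite{SC,Woj}. So $\dot X\cdot\dot V$ does not decrease there, and $|\dot X|$ is continuous. The jumps at the times $t_j$ and the boundary values of $\dot X$ are bounded by $f$. Therefore
\[
\int_0^t|\dot V|^2\,\dd s\le L^Cf(a+f).
\]
This integral and $f$ control $\max|\dot X|^2$ up to a factor $L^C$. They also control $|\dot V_j|^2$, because no reflection occurs within time $L^{-72}$ of $t_j$. Thus $a^2\le L^Cf(a+f)$, which proves the claim.

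\step{Step 3: Shadowing and comparison of the laws.}
Fix the values of the kicks. Define $\tilde{\mathcal F}$ like $\mathcal F$, with each $\Phi^j$ followed by the kicks at time $t_{j+1}$. It is $\delta L^C$-close to $\mathcal F$ in $C^2$. Let $\gamma$ be a regular noisy path. For large $C_0$, the inverse function theorem gives a locally unique $\gamma'$ with $\mathcal F(\gamma')=\tilde{\mathcal F}(\gamma)$ and $|\gamma'-\gamma|\le\delta L^C$. This $\gamma'$ is a true orbit.

The map $\gamma\mapsto\gamma'$ is injective, because $\tilde{\mathcal F}$ is injective on balls of radius $L^{-C}$. The induced map $Z_0\mapsto Z_0'$ has Jacobian
\[
|\det D\tilde{\mathcal F}(\gamma)|\,/\,|\det D\mathcal F(\gamma')|=1+O(\delta L^C),
\]
and it changes the Gibbs density by a factor of the same form. So the law of $Z_0'$, restricted to regular paths, is at most $(1+\delta L^C)\mu$. After averaging over the noise it has mass $1-O(L^{-26})$. It is therefore within $O(L^{-26})$ of $\mu$ in total variation, which gives the coupling. \qed

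\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

We first replace $F$ by a function $\psi$ of a large block. We then show that $\psi$ is almost unchanged by successively larger classes of moves: of one isolated sphere, of a colliding pair, of a special arrangement of many spheres, and finally of the spheres of the gas itself.

\subsection{Localization}

Let $\Psi=\sqrt L\,F$ and $D=\exp(R^{0.91})=L^{o(1)}$. Let $\psi_y^s$ be the conditional expectation of $\Psi\circ\Phi_s$ given the configuration in $[y-5D,y+5D]$, and put $\psi_y=\psi_y^0$. By \eqref{slow} and \eqref{bessel},
\begin{equation}\label{block}
\frac1L\int\|\psi_y\|^2\dd y\le CD,\qquad \frac1L\int\|\psi_y^s-\psi_y\|^2\dd y\le\frac{CDR^2}L\quad\text{for }|s|\le R.
\end{equation}
Let $\kappa_i^s=\Phi_{-s}\kappa_i\Phi_s$ be a kick at time $s$, and define
\[
\mathcal E_y=\sum_{s\in\Z,\,|s|\le R}\ \E\sum_{i:\,|x_i(s)-y|\le4D}|\psi_y\circ\kappa_i^s-\psi_y|^2 .
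\]

\begin{lemma}\label{lem:loc}
The average of $\mathcal E_y$ over $y\in\T_L$ is at most $L^{-1+o(1)}$.
\end{lemma}

\begin{proof}
Call a trajectory tame if $\int_{-2R}^{2R}\sum_i(|v_i|-R)_+\dd t\le1$ and if, at all times of a grid of mesh $1/\lceil R\rceil$ in $[-2R,2R]$, every interval of length $R^2$ contains an empty interval of length $10$. By (A1) and stationarity this fails with probability at most $e^{-cR^2}$. During one time step no influence crosses such an empty interval. So a disagreement between two tame trajectories spreads by at most $2R^2$ per step, and by less than $R^5$ in total.

Let $\tilde Z$ be obtained from $Z\sim\mu$ by resampling outside the block. Except with probability $e^{-cR^2}$, the trajectories of $Z$, $\tilde Z$ and their images under the kicks are tame. Then $\kappa_i^s$ makes the same change in $Z$ and in $\tilde Z$, and this change is confined to distance $R^5$ from sphere $i$. In particular it does not alter the conditional law of the outside. By Jensen's inequality, the increments of $\psi_y^s$ under $\kappa_i^s$ are bounded in $L^2$ by those of $\Psi\circ\Phi_s$. The exceptional event contributes at most $L^Ce^{-cR^2}$, by the $L^4$-bound in \eqref{slow}.

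The squared increments of $\Psi\circ\Phi_s$, summed over all $i$, have expectation $2L\langle F,\cN F\rangle\le C$. Averaging over $y$ gives a factor $CD/L$. Finally \eqref{block} allows us to replace $\psi_y^s$ by $\psi_y$, since a block contains at most $CD$ spheres.
\end{proof}

Until the last step of the proof we fix $y$ with $\mathcal E_y\le L^{-1/2}$, translate it to the origin, and write $\psi=\psi_y$. All constructions take place in $[-3D,3D]$. We regard $\psi$ as a function of trajectories, evaluated at time zero, so that a trajectory may be specified by its state at any convenient time.

We shall consider \emph{families} of trajectories divided into \emph{fibres}. In a fibre a group of spheres varies with fixed totals, and the state of all other spheres is fixed. The Gibbs weight is constant on a fibre. Moreover $\dd w=\dd(|w|^2/2)\,\dd\theta$ in polar coordinates, so fixing the energy just eliminates the transverse energy of one sphere. The conditional measure is Lebesgue measure in the remaining coordinates.

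\begin{definition}
A quantity is \emph{negligible} if it is at most $L^{-1/2+o(1)}$. A family is \emph{flat} if the $\mu$-integral over it of $|\psi-\text{mean of $\psi$ on the fibre}|^2$ is negligible.
\end{definition}

Suppose that two random trajectories $Z,Z'$ lie in the same fibre of a flat family, and that their laws are at most $L^{o(1)}\mu$. Then $\E|\psi(Z)-\psi(Z')|^2$ is negligible. We call the passage from $Z$ to $Z'$ a \emph{move}. By the triangle inequality, the same conclusion holds for a chain of $L^{o(1)}$ moves. Each lemma below loses one more factor $L^{o(1)}$, and this happens only a bounded number of times.

\subsection{Scales}

Let $W=(x_-,x_+)$ be a window with integer endpoints and length $\ell\in[R^{0.9},2R^{0.99}]$. The \emph{depth} of a point is its axial distance from $\T_L\setminus W$. Fix a large absolute integer $K_0$, and put $K_1=10^4K_0$, $K=100K_1$ and $\eta=10^{-3}/K$. Define
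\[
T=R^{1.01}\ell^{-1/2},\quad t_*=R^{-0.005}T,\quad U=R^{-1.02}\ell^{3/2},\quad H=KUT,\quad d=10^{-3}UT,\quad M=\exp(R^{-0.01}U^2).
\]
The following relations hold, where $\ll$ means smaller by a power of $R$:
\begin{equation}\label{scales}
1\ll U\ll T\ll U^2\ll\ell\ll R,\qquad H\ll\ell,\qquad R\ll t_*\sqrt\ell .
\end{equation}
In particular $R^{C\ell}$ and all fixed powers of $M$ are $L^{o(1)}$. We have $M\ge\exp(R^{0.65})$ always, and $M\ge\exp(R^{0.92})$ if $\ell\ge R^{0.99}$.

We take $\eps$ so small that two conditions hold. First, $\Omega$ contains $2K$ points, called \emph{lanes}, at distance at least $3$ from each other and from $\partial\Omega$. Second, the part of $\partial\Omega$ within distance $K_1$ of any point is empty or a single, nearly flat arc. We take $z$ so small that $\rho\le\eta/100$.

\subsection{One sphere and two spheres}

A sphere is \emph{hot} if $|w|^2/2\ge\rho\ell/100$, and \emph{cold} if $|w|\le K_1U$.

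\begin{lemma}\label{lem:one}
Consider trajectories in which a hot sphere stays at axial distance larger than one from all others during a time interval of length $t_*$ in $[-R,R]$. Let a fibre consist of all values of its transverse position and direction in that interval. This family is flat.
\end{lemma}

\begin{proof}
Partition the unit tangent bundle of $\Omega$ into cells of diameter at most $\delta$ and volume at least $c\delta^3$, using the Voronoi cells of a net and arcs of directions. Let $\mathsf Q$ be the averaging operator on the cells. Then $\|(1-\mathsf Q)f\|^2$ is bounded by a constant times the mean square increment of $f$ under a kick.

Choose two integer times in the given interval, at least $t_*/2$ apart. Let $\mathsf U$ be the unitary operator of the transverse billiard flow between them. By \eqref{scales} the distance travelled is much larger than $\log(1/\delta)$. The indicator of a cell can be approximated within $\delta^{20}$ in $L^1$ by a smooth function supported in the interior, of $C^2$-norm at most $\delta^{-C}$. So (A3) gives $\|\mathsf{QUQ}f\|\le\|f\|/2$ for $f$ of mean zero. Hence
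\[
\|f\|=\|\mathsf Uf\|\le\|(1-\mathsf Q)\mathsf Uf\|+\|(1-\mathsf Q)f\|+\tfrac12\|f\| .
\]
Apply this on each fibre and integrate. The result is bounded by $C\mathcal E_y$.
\end{proof}

Next we let a pair of spheres vary with fixed totals, and with total transverse energy between $\rho\ell$ and $\ell$. The line of its centre of mass is then fixed. The two lines are described by their relative speed $\omega$ and the time $\tau$ at which their distance is one. The state at time $\tau$ is \emph{incoming} if the lines approach each other, and \emph{outgoing} otherwise.

\begin{lemma}\label{lem:two}
Fix $A>0$. Let $|\tau_0|\le R/2$ and $R^{-1}\le\omega_0\le2K_1U$. Suppose that, whenever $|\tau-\tau_0|\le2$ and $|\omega-\omega_0|\le2R^{-3}$, all other spheres stay at axial distance larger than one from the pair during $|t-\tau_0|\le t_*+3$. Consider the incoming and outgoing states with $|\tau-\tau_0|\le1$ and $|\omega-\omega_0|\le R^{-3}$ in which one of the two spheres is cold and is at distance at least $M^{-A}$ from the wall. With all these states in one fibre, the family is flat.
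\end{lemma}

\begin{proof}
Call the left sphere $\pa$ and the right sphere $\pc$. We use collisions with normal $\bn=(n_1,n_\perp)$ from $\pa$ to $\pc$, where $r=|n_\perp|$ is so small that neither sphere meets the wall while their axial distance is less than one. With impulse $I$, the outgoing data are
\begin{equation}\label{coll}
\begin{gathered}
I=\omega n_1+(w_\pa-w_\pc)\cdot n_\perp,\qquad \omega'=2In_1-\omega,\qquad w_\pc'=w_\pc+In_\perp,\\
\tau'=\tau+(1-n_1)(1/\omega+1/\omega').
\end{gathered}
\end{equation}
The incoming and the outgoing state lie on the same trajectory, so $\psi$ takes the same value on them. In terms of the collision time and the normal, Lebesgue measure on the relative position is $I\,\dd t\,\dd\bn$.

\step{Step 1: Two hot spheres.}
Let $e=|w_\pc|^2/2$ range over the values for which both spheres are hot. Apply Lemma~\ref{lem:one} to each sphere, before $\tau$ for incoming states and after $\tau$ for outgoing states. Up to negligible errors, $\psi$ is then given by functions $f_{\rm in}(\tau,\omega,e)$ and $f_{\rm out}(\tau,\omega,e)$.

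Let $\zeta=R^{-20}$. Prescribe $\tau'-\tau\in[\zeta,2\zeta]$, $|\omega'-\omega|\le\zeta$ and $|e'-e|\le\zeta$. Then \eqref{coll} determines $r\asymp\sqrt{\omega\zeta}$, and $I$, and $(w_\pa-w_\pc)\cdot n_\perp$. The identity $e'-e=Iw_\pc\cdot n_\perp+I^2r^2/2$ determines $w_\pc\cdot n_\perp$. Both $w_\pa\cdot n_\perp/r$ and $w_\pc\cdot n_\perp/r$ are $o(1)$, so they are attained by directions almost perpendicular to $n_\perp$. The increments depend on $r$ and on the two directions with derivatives at most $R^C$. Hence collisions away from the wall produce this box of increments with density at least $R^{-C}$.

It follows that $f_{\rm in}(\cdot)-f_{\rm out}(\cdot+\iota)$ has negligible mean square when $\iota$ is uniform in the box. Comparing two values of $\iota$ and chaining $R^C$ overlapping boxes shows that $f_{\rm in}$ and $f_{\rm out}$ equal one constant, up to negligible errors.

\step{Step 2: Heating a cold sphere.}
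By symmetry it suffices to treat incoming states with $\pc$ cold. Apply Lemma~\ref{lem:one} to $\pa$ only. This gives functions $f_{\rm in}$ and $f_{\rm out}$ of $(\tau,\omega,q_\pc,w_\pc)$, which we use in the region $|w_\pc|\le|w_\pa|/2$.

Now let $\zeta=M^{-A-1}$. Prescribe $\Delta=In_\perp$ with $|\Delta|\asymp\zeta$, and $\omega'-\omega=\beta$ with $|\beta|\le\zeta^3$. These data determine $I$ and $\bn$. They also determine $(w_\pa-w_\pc)\cdot n_\perp/r=o(1)$, which can be solved for the direction of $w_\pa$. As before, $(\Delta,\beta)$ has density at least $M^{-C}$. For fixed $(\Delta,\beta)$ the collision acts by a map of the form
\[
\Sigma_{\Delta,\beta}(\tau,\omega,q,w)=\big(\tau+a_1(\omega),\ \omega+\beta,\ q+a_2(\omega,w),\ w+\Delta\big),\qquad |a_1|+|a_2|\le R^C\zeta^2 .
\]
This map preserves Lebesgue measure. Moreover $f_{\rm in}-f_{\rm out}\circ\Sigma_{\Delta,\beta}$ has negligible mean square, on average over $(\Delta,\beta)$.

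Choose two parameter values for which this mean square is negligible, with nearly opposite vectors $\Delta,\tilde\Delta$. Then $f_{\rm in}$ is invariant under $\Sigma=\Sigma_{\tilde\Delta,\tilde\beta}^{-1}\Sigma_{\Delta,\beta}$ up to a negligible error, and $\Sigma$ adds $\Delta-\tilde\Delta$ to $w_\pc$. After a number of iterations of order $\sqrt\ell/\zeta=L^{o(1)}$, the same for the whole fibre, $\pc$ carries about one eighth of the transverse energy. Meanwhile $\tau$, $\omega$ and $q_\pc$ have moved by at most $R^C\zeta$, so $\pc$ has stayed away from the wall. Since $\Sigma$ preserves Lebesgue measure, the errors simply add. Step 1 completes the proof.
\end{proof}

When we apply this lemma, we take $\tau_0$ and $\omega_0$ from grids with $R^C$ points, so that the error bounds can be summed.

\subsection{Zigzags}

We call totals $S$ \emph{standard} for $W$ if, with $n=S^0$, the four numbers
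\[
|n/\ell-\rho|,\qquad |S^1|/\ell,\qquad |S^2/\ell-3\rho/2|,\qquad |S^3-n(x_-+x_+)/2|/\ell^2
\]
are at most $\rho/100$. We shall start from totals for which they are at most $\rho/200$. Adding or removing boundedly many spheres of speed $O(U)$ then keeps the totals standard.

We index $n$ spheres by consecutive integers. Only the residue of the first index modulo $2K$ matters; we call it the \emph{type}. To simplify the notation we write the indices as $1,\dots,n$. Sphere $i$ is \emph{frozen} if at time zero it is within $R^{-2}$ of lane number $i$ modulo $2K$, and $|w_i|\le R^{-2}$. Frozen spheres in different lanes do not touch for $|t|\le R$.

\begin{definition}
Take $|\bar u|\le1/10$ and points $y_0<\dots<y_n$, with gaps $d_i=y_i-y_{i-1}$, such that
\[
10/\eta\le d_i\le2d,\quad |d_{i+1}-d_i|\le\eta d_i,\quad d_1,d_n\ge d/2,\quad |y_0-x_--H|,\ |y_n-x_++H|\le H/100 .
\]
In the frame moving with velocity $\bar u$, let the $i$-th reference line pass through $y_{i-1}$ at time $(-1)^{i-1}T$ and through $y_i$ at time $(-1)^iT$. A \emph{zigzag} is a state of $n$ spheres at time zero in which the $i$-th line is within $\eta d_i$ of the $i$-th reference line at the times $\pm T$, for some such data, and in which all spheres but one are frozen. It is \emph{pinned} if the data satisfy $y_{n-j}=x_+-H-jd$ for $j=0,1,2$.
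\end{definition}

The lines of zigzags form a convex set, and so do those of pinned zigzags. All standard totals are attained by a pinned zigzag that follows its reference lines exactly. To see this, let the gaps decrease geometrically from $d$ to about $1/\rho$ at both ends. This uses $O(\log R)$ spheres and length $o(\ell)$. In between, let $d_i$ be affine in $i$. Its mean adjusts the total length, its slope adjusts $S^3$, and $\bar u$ adjusts $S^1$. The axial energy of any zigzag is at most $n/100+2d\ell/T^2=n/100+o(\ell)$. So the sphere that is not frozen takes the remaining energy, which is at least $\rho\ell$, and it is hot. For given standard totals, the zigzags have volume between $R^{-C\ell}$ and $R^{C\ell}$.

The following properties are read off from the definition, using $\eta K=10^{-3}$.
\begin{itemize}
\item[(Z1)] For $|t|\le1.1T$, line $i$ stays at distance at least $d_i$ from all lines except $i\pm1$. Lines $i$ and $i+1$ cross within $T/100$ of the time $(-1)^iT$, with relative speed in $[R^{-1},U]$.
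\item[(Z2)] For $|t|\le KT$, all lines have depth at least $0.98H$, and lines in the same lane stay at distance larger than one.
\item[(Z3)] For each sign, one line is the rightmost throughout $1.1T\le\pm t\le KT$, at distance at least $d/30$ from the others. We call it the \emph{arm}. It is line $n$ if $\pm1=(-1)^n$, and line $n-1$ otherwise.
\end{itemize}

An \emph{exterior} $\gamma$ is a trajectory of the remaining spheres, evolving on their own. It is \emph{quiet} if all its spheres have depth at most $0.9H$ for $|t|\le2T$.

\begin{lemma}\label{lem:zig}
Let a fibre consist of all zigzags with given standard totals $S$ and given type, together with a given quiet exterior $\gamma$. This family is flat. The same holds for pinned zigzags. In the pinned case we may also add to $\gamma$ one frozen sphere in lane $n+1$ which, for $|t|\le1.1T$, does not meet $\gamma$ and stays at least $d/10$ to the right of all lines, except that it may approach and cross line $n$ when $(-1)^nt\ge T/2$.
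\end{lemma}

\begin{proof}
Suppose that one of the spheres $i,i+1$ is hot. Follow the flow towards the crossing time of their lines. By (Z1) the hot sphere is axially isolated until then, and the frozen spheres pass each other. Since $t_*\ll T$, Lemma~\ref{lem:two} applies at the crossing. So a single move can do three things: change the two lines by opposite amounts of size at most $R^{-8}$, make either sphere the hot one, and choose new transverse coordinates.

Let $Z,Z'$ be independent and uniform in a fibre. Join their lines by a segment, divided into $R^C$ steps of size $R^{-10}$. To make one step, first pass the heat to sphere $1$. Then, for $i=1,\dots,n-1$, put line $i$ in its new position, and pass the discrepancy and the heat on to sphere $i+1$. The last line is then correct because the totals agree. Use fresh uniform transverse coordinates at each move, and finish with sweeps that install those of $Z'$.

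At each stage, $n-1$ of the lines are convex combinations of the corresponding lines of $Z$ and $Z'$, and one of $Z,Z'$ has weight at least $1/3$ in all of them. Their density is therefore at most $R^{C\ell}=L^{o(1)}$. So we have a chain of $R^C$ moves from $Z$ to $Z'$. The extra frozen sphere does not interfere, because sphere $n$ is followed in a non-frozen state only towards its crossing with line $n-1$.
\end{proof}

We write $\bar\psi_W(\gamma,S)$ for the mean of $\psi$ on the first of these fibres. We often omit $W$ and $S$. It is then understood that a sphere which passes between the exterior and the zigzag takes its totals along.

\subsection{Expansion of the gas into the window}

Let $\mu_W$ be the Gibbs measure in $\T_L\setminus W$, and let $W^\circ$ be $W$ shortened by $10$ at each end. As reference measures we use the products of three factors:
\begin{itemize}
\item $\mu_{W^\circ}$, for the configuration of the gas at a given time $|t_0|\le1$;
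\item Lebesgue measure for at most four \emph{extra} spheres within distance $2H$ of $x_+$, of speed at most $K_1U$;
\item Lebesgue measure on standard totals, with counting measure for $n$.
\end{itemize}
Overlapping configurations are excluded. A set is \emph{rare} if, for every $A$, its measure is at most $M^{-A}$ for large $L$, uniformly in $W$ and $t_0$. We write $f\approx g$ if $|f-g|\le L^{-1/10+o(1)}$ outside a rare set.

On the fibres above, $\mu$ and the product of a reference measure with Lebesgue measure differ by a factor at most $R^{C\ell}$. So, by Chebyshev's inequality, a negligible mean square error implies $\approx$. The relation $\approx$ survives a change of measure with density at most $M^C$, and it can be chained $M^C$ times.

\begin{lemma}\label{lem:quiet}
Let $\sigma\le2K_1U$, and restrict the extra spheres to $\sum|v|^2\le\sigma^2$. Outside a rare set, the exterior satisfies
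\[
\int_{|t-t_0|\le KT}\ \sum_{i:\,\operatorname{dist}(x_i,W)\le R^2}\big(|v_i|-\sigma-U\big)_+\,\dd t\le e^{-U^2/10}.
\]
\end{lemma}

\begin{proof}
We treat $t\ge t_0$ and leave out the totals, whose range has measure at most $R^C$. At time $t_0$ the reference measure is at most $R^Ce^{\sigma^2/2}\lambda/\Xi^\circ$, where $\Xi^\circ$ is the partition function of $\mu_{W^\circ}$. Since $\lambda$ is invariant, this bound holds at all times.

Let $\mathcal D$ be the sum of the distances of all spheres from $\T_L\setminus W^\circ$. Let $\nu$ be the probability measure proportional to $e^{-\mathcal D/T}\lambda$. By (A1) its partition function is at most $e^{CT}\Xi^\circ$. Initially $\mathcal D\le8H\ll TU^2$. Stop the evolution when $\mathcal D$ reaches $TU^2/10$. At each time, the law of the trajectories that have not been stopped is at most
\begin{equation}\label{dom}
\exp\big(\sigma^2/2+U^2/10+CT\big)\,\nu .
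\end{equation}
We have $\dot{\mathcal D}\le\mathcal V:=\sum_{x_i\in W^\circ}|v_i|$, and (A1) gives $\int e^{a\mathcal V}\dd\nu\le e^{C(a)T}$ for every $a$. Stopping before time $t_0+KT$ forces $\int(\mathcal V-U^2/(20K))_+\dd t\ge1$, the integral being taken up to the stopping time. Choose $a$ to be a large constant and recall that $T\ll U^2$. Then \eqref{dom} and Markov's inequality show that this event has measure at most $e^{-U^2}$.

By \eqref{dom} and the Gaussian tail of the velocities, the integral in the statement, taken up to the stopping time, has mean at most
\[
R^C\exp\big(\sigma^2/2+U^2/10+CT-(\sigma+U)^2/2\big)\le e^{-U^2/3}.
\]
Markov's inequality finishes the proof.
\end{proof}

Thus all spheres near $W$ move with speed at most $\sigma+U$, up to a displacement smaller than any power of $1/M$. In particular, if the extra spheres start at depth at most $H/2$, then the exterior is quiet outside a rare set, since $(2K_1+1)U(2T+1)\le H/20$.

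\subsection{Absorbing a sphere}

We first absorb a sphere that flies ahead of the expanding gas.

\begin{lemma}\label{lem:probe}
Fix $|t_0|\le1$ and a sign. Let $\gamma$ be an exterior with at most three extra spheres. Let $\pp$ be a further extra sphere, which at time $t_0$ is within distance $10$ of $x_+$ and has axial velocity $u$ with $\mp u\ge3U$. Suppose that, for $0\le\pm(t-t_0)\le KT$, the sphere $\pp$ does not collide with $\gamma$, and all spheres of $\gamma$ have depth at most $20+0.85|u||t-t_0|$. On the set where this holds, $\bar\psi(\gamma\cup\pp)\approx\bar\psi(\gamma)$.
\end{lemma}

\begin{proof}
We change the state of $\pp$ gradually, and the zigzag compensates the totals. For each state of $\pp$, let $G(\pp)$ be the mean of $\psi$ over pinned zigzags. At the start $G(\pp)\approx\bar\psi(\gamma\cup\pp)$, by Lemmas~\ref{lem:zig} and~\ref{lem:quiet}.

\step{Step 1: The path.}
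First freeze $\pp$ in lane $n+1$ and shift its line by $U/2$ to the left. Next interpolate linearly between this line and the constant line $y_n+d/2$. The latter crosses the two arms at times of modulus about $2T$ and $4T$. Finally interpolate linearly to the line that continues the zigzag with one more gap $d$. This last part uses the arm $n$, and the modulus of the crossing time decreases from about $2T$ to about $T$. Divide the interpolations into steps of size $R^{-10}$. Randomize each frozen state uniformly in a ball of that radius, so that its density is at most $R^C$.

Lemma~\ref{lem:zig} applies along the path, outside a rare set. Indeed, if $\pp$ starts at depth at most $H/2$, then $\gamma\cup\pp$ is quiet by Lemma~\ref{lem:quiet}. Otherwise $\pp$ does not meet $\gamma$ for $|t|\le2T$, and the last assertion of Lemma~\ref{lem:zig} applies.

All crossing times have modulus at most $1.02H/|u|$. Up to these times, and for a further time $t_*+3$, the spheres of $\gamma$ have depth at most $0.9H$. Since $U/2>30$, the lines of the path stay ahead of them. By (Z2) and (Z3), $\pp$ and the arm are isolated as required in Lemma~\ref{lem:two}.

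\step{Step 2: Bringing the heat to the arm.}
Start with sphere $n$ hot. If the arm is line $n$, there is nothing to do. Otherwise use Lemma~\ref{lem:two} at the crossing of the lines $n-1$ and $n$. Their relative speed is of order $U$, so the incoming and the outgoing state on these lines belong to one fibre. A move therefore leads to the trajectory in which, beyond the crossing, the hot sphere follows line $n-1$ and a frozen sphere in lane $n$ follows line $n$.

\step{Step 3: One step of the path.}
Take the zigzag uniformly in a small box around an exact pinned zigzag. Bring the heat to the arm, and use Lemma~\ref{lem:two} to change the state of $\pp$ and, by the opposite amount, the line of the arm. Then reverse Step 2. The result is again a pinned zigzag, since $U\ll d$. Hence the values of $G$ at consecutive points of the path are related by $\approx$.

Only the first step needs further comment. It changes $\tau$ by less than one. Moreover $\pp$ is cold, but it must be at distance $M^{-A}$ from the wall at time $\tau$. Confine the line of the arm to within $M^{-A-1}$ of a fixed line. This is allowed by the tolerance $\eta d$, and it costs a factor $M^C$ in the density. Then $\tau$ is determined by the line of $\pp$, up to $R^CM^{-A-1}$. Since the transverse flow preserves Lebesgue measure, the condition fails on a set of measure at most $R^CM^{-A}$. Here $A$ is arbitrary.

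At the end of the path, $\pp$ and the zigzags of such a box form zigzags with $n+1$ spheres. So $G(\pp)\approx\bar\psi(\gamma)$ by Lemma~\ref{lem:zig}.
\end{proof}

The first sphere of the gas need not fly ahead of the others. We reach it with auxiliary spheres released by the zigzag. A sphere that simply rebounds from the gas might be caught by the disturbance it has created. We avoid this by splitting the recoil between two spheres.

\begin{lemma}\label{lem:edge}
Let $X\sim\mu_W$, and let $\pb$ be the first sphere to the right of $W$. On the set where $x_\pb\le x_++1$, we have $\bar\psi(X)\approx\bar\psi(X\setminus\pb)$.
\end{lemma}

\begin{proof}
Fix $A$, and put
\[
m=M^{-A},\qquad \zeta=m^3,\qquad J=1000U,\qquad V=K_0J,\qquad s_0=m/(1000J),\qquad t_1=10/V .
\]
Call a configuration \emph{regular} if it has no sphere in $W$ other than $\pb$, if $x_+-3\le x_\pb\le x_++1$, and if the following holds within distance $20$ of $x_+$. All speeds are at most $U$, all spheres are at least $m$ away from contact with each other and with the wall, and $x_i\ge x_\pb+m$ for $i\ne\pb$. By (A1), $X$ is regular, even with $2m$ in place of $m$, outside a set of measure $CM^{-A}$. As $A$ is arbitrary, we may ignore this set. In a regular configuration, $\pb$ has no collision during $|t|\le3s_0$, outside a rare set.

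Let $\mathsf V_{t,\Delta}$ add $\Delta$ to the velocity of $\pb$ at time $t$. On the state at time zero this is the translation by $(-t\Delta,\Delta)$. Take $\Delta$ uniform in the set with axial component in $[4U,5U]$ and transverse components at most $\zeta$. Take $t$ uniform in $[0,\zeta]$, or uniform in $[s_0,s_0+\zeta]$. Steps 1--3 show that
\begin{equation}\label{velo}
\bar\psi(X)\approx\bar\psi(\mathsf V_{t,\Delta}X)\quad\text{for regular $X$, under }\mu_{W^\circ}.
\end{equation}

\step{Step 1: Three collisions.}
Let $\be$ be the axial unit vector. Let $\boldsymbol\nu$ be the transverse unit vector from the nearest wall point to $q_\pb$, and let $\bt\perp\boldsymbol\nu$ be a transverse unit vector. By convexity, the half-plane through $q_\pb$ with inner normal $\boldsymbol\nu$ is free of walls up to distance $K_1$. Put
\[
\bff=\tfrac{\sqrt3}2\bt+\tfrac12\boldsymbol\nu,\qquad \bg=\tfrac12\bt-\tfrac{\sqrt3}2\boldsymbol\nu .
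\]
We add three spheres $\pa,\pc,\pp$, with the following collisions.
\begin{enumerate}
\item At time $-t_1$, $\pp$ hits $\pc$ with impulse $8J$ and normal $\frac14\be+\frac{\sqrt{15}}4\bff+O(1/K_0)$. The velocity of $\pc$ before the collision is $12U\be-2\sqrt{15}J\bff$. The velocity of $\pp$ afterwards is $(24U-2J)\be+V\bg$.
\item At time $t$, $\pa$ hits $\pb$ from the left and transfers the momentum $\Delta$. Up to $O(\zeta)$, the velocity of $\pa$ afterwards is $u_\pb\be+\sqrt8J\bff$, where $u_\pb$ is the original axial velocity of $\pb$.
\item At time $t+s_0$, $\pp$ hits $\pa$ with impulse $3J$ and normal $\bn=\frac13\be-\frac{\sqrt8}3\bff+O(1/K_0)$.
\end{enumerate}
The normals point away from $\pp$, and we keep their $\be$-components exactly $1/4$ and $1/3$. The collision law determines their $\bg$-components, which are about $-7/K_0$ and $1/K_0$. Relative to $\pb$, and up to $O(1/K_0)$, the spheres $\pa$ and $\pp$ are at $-\be$ and $-\frac43\be+\frac{\sqrt8}3\bff$ at the third collision. During $[-2t_1,2s_0]$ the sphere $\pc$ is at $-\frac{13}{12}\be-10\bg+(\frac{\sqrt8}3+\frac{\sqrt{15}}4)\bff$, with the same precision. The axial velocities are as follows.
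\[
\begin{array}{c|cccc}
&\pb&\pa&\pc&\pp\\\hline
\text{before}&u_\pb&\in[3U,6U]&12U&24U\\
\text{after}&\in[3U,6U]&J+u_\pb&2J+12U&24U-3J
\end{array}
\]
The final transverse speeds of $\pa$ and $\pc$ are $O(J/K_0)$. We stop at a fixed time $t_+$, about $s_0U/J$ after the third collision. This is before $\pa$ catches up with $\pb$.

Randomize the remaining coordinates of $\pa,\pc,\pp$ in balls of radius $\zeta$. The three collisions are transversal, so they persist. The time and the impulse of the second collision, together with the tangential velocity of $\pa$, are coordinates for $\pa$, with Lebesgue density $|\Delta|^{-1}$. So, given $X$, the three spheres have density at most $M^C$. Until time zero they evolve independently of $X$, as we check in Step 2. From then until $t_+$, the four spheres $\pa,\pb,\pc,\pp$ evolve independently of $X\setminus\pb$. By Liouville's theorem and Lemma~\ref{lem:quiet}, the laws at the times $-2t_1$ and $t_+$ are at most $M^C$ times a reference measure, outside a rare set.

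\step{Step 2: Before the collisions.}
Run time backwards. The spheres of $X$ have speed at most $U$ by Lemma~\ref{lem:quiet}, so they stay axially clear of $\pa,\pc,\pp$. The latter are axially separated from each other after time $1/U$. Until then $\pp$ and $\pc$ move away from the wall, and $\pa$ is reflected at most once. Since $\bff$ makes an angle of $30^\circ$ with the wall, $w_\pa\cdot\bff>0$ on both sides of this reflection.

Consequently the $\bff$-coordinates of $\pa$ and $\pc$ differ by at least $1.8$ throughout. Between the first and the third collision,
\[
(v_\pp-v_\pa)\cdot\bn\ge J/3-O(U)-O(J/K_0)>0,
\]
so $\pp$ and $\pa$ separate backwards in time. Before the first collision they are separated by their $\bg$-coordinates. The spheres $\pp$ and $\pc$ leave their collision along straight lines. So there are no other collisions.

We now apply Lemma~\ref{lem:probe} backwards in time from $-2t_1$, successively to $\pp$, $\pc$ and $\pa$. If $\gamma$ denotes the exterior consisting of $X$ and the three spheres, we obtain $\bar\psi(\gamma)\approx\bar\psi(X)$.

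\step{Step 3: After the collisions.}
Delete $\pp$ at time $t_+$, and apply Lemma~\ref{lem:quiet} with the extra spheres $\pa,\pb,\pc$. Since $\sqrt5<2.24$, all speeds are at most $2.3J$ when $K_0$ is large. The sphere $\pp$ moves to the left with axial speed at least $2.9J$. It is axially clear of all spheres except $\pa$ and $\pc$, and it is clear of these after time $2/J$.

It does not meet them in the meantime. The third collision exchanges normal velocities, so afterwards $v_\pp\cdot\bn\le-2.6J$. Hence the separation of $\pa$ and $\pp$ along $\bn$ increases until $\pp$ reaches the wall. When $\pp$ has advanced by $1/2$ along $\bg$, it has not yet reached the wall, because $\sqrt8/6>\sqrt3/4$. At that moment its $\bt$-coordinate exceeds that of $\pa$ by $\sqrt6/3+1/4-O(1/K_0)>1$, and it exceeds that of $\pc$ by more. Its $\bt$-velocity remains at least $V/3$, also after a reflection.

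Thus Lemma~\ref{lem:probe} removes $\pp$, forwards in time. In the remaining exterior, run time backwards from $t_+$. The spheres of $\mathsf V_{t,\Delta}X$ have speed at most $8U$, while $\pa$ and $\pc$ recede with speeds close to $J$ and $2J$. These two keep transverse distance at least $9$ until they are axially separated. So Lemma~\ref{lem:probe} removes $\pc$ and then $\pa$. This gives $\bar\psi(\gamma)\approx\bar\psi(\mathsf V_{t,\Delta}X)$. The totals match because collisions conserve them, and \eqref{velo} follows.

\step{Step 4: Extraction of $\pb$.}
Use \eqref{velo} twice, with the same $\Delta$ and with times $t\in[s_0,s_0+\zeta]$ and $t'\in[0,\zeta]$. It follows that $\bar\psi$ is invariant, in the sense of $\approx$, under $\mathsf V_{t',\Delta}^{-1}\mathsf V_{t,\Delta}$. This map translates the position of $\pb$ by $-(t-t')\Delta$. Iterate it at most $M^C$ times, until $\pb$ has moved to the left by a distance between $2$ and $3$.

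Moving the leftmost sphere to the left does not decrease its distance from any other sphere, and the total transverse displacement is at most $\zeta$. So all intermediate configurations are regular. Their laws are at most $C\mu_{W^\circ}$, since translations preserve the Gibbs weight. Now apply \eqref{velo} once more. The sphere $\pb$ then has axial velocity at least $3U$ and is axially clear of $X\setminus\pb$. Lemma~\ref{lem:probe}, backwards in time, removes it.
\end{proof}

\subsection{Conclusion of the proof}

For a configuration $Y$, let $\bar\psi[Y,W]$ be the value of $\bar\psi_W$ at the part of $Y$ outside $W$ and at the totals $S_W(Y)$. We number the spheres of $Y$ from left to right, up to a shift specified below. This determines the type.

\step{Step 1: Moving the window.}
Let $W'=(x_-,x_++1)$ and $Y\sim\mu$. We claim that, for every type,
\begin{equation}\label{slide}
\big|\bar\psi[Y,W]-\bar\psi[Y,W']\big|\le L^{-1/10+o(1)}\quad\text{with probability at least }1-M^{-1}.
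\end{equation}
By the hard core condition, $[x_+,x_++1]$ contains a bounded number of spheres. We absorb them one by one with Lemma~\ref{lem:edge}. By (A1), each of the successive exteriors has law at most $C\mu_W$.

By (A2), the totals are standard outside an event of probability $e^{-c\ell}$, which is rare. They also have conditional density at most $R^C$, outside a rare event. For $S^1$ and $S^2$ this follows from the Gaussian velocities. For $S^3$, note that with probability $1-e^{-c\ell}$ some unit cell of $W$ contains exactly one sphere and has empty neighbouring cells; the axial position of that sphere is uniform. So Lemma~\ref{lem:edge} applies under the law of $Y$.

When $[x_+,x_++1]$ has been emptied, we have $\bar\psi_W\approx\bar\psi_{W'}$. Indeed, the scales of $W$ and $W'$ differ by a factor $1+O(1/\ell)$, so the two sets of zigzags share a box around an exact zigzag. This proves \eqref{slide}. By reflection, the same holds at the left end.

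\step{Step 2: Zigzags occur spontaneously.}
In $[-2D,-D]$ choose $\lfloor D/R^3\rfloor$ windows of length $\ell=\lceil R^{0.9}\rceil$, at mutual distances at least $R^2$. In each of them fix an exact zigzag with first index $1$, with $\lfloor\rho\ell\rfloor$ spheres, zero momentum, energy $3\rho\ell/2$, and centre of mass in the middle. Call the window a \emph{seed} if its content is a zigzag with the following properties: its lines are within $R^{-10}$ of the fixed ones, its first sphere is hot, and the transverse energy of that sphere is within one of the fixed value.

This event has probability $p\ge\exp(-CR^{0.9}\log R)$. Therefore $pD/R^3\to\infty$. By (A2) and Chebyshev's inequality, the number of seeds is at least half its mean with probability $1-o(1)$.

Condition on a given window $W_0$ being a seed, and number the spheres starting from it. The outside then has law $\mu_{W_0}$. It is independent of $S_{W_0}$, which has density at most $R^C$. Since $1/p=L^{o(1)}$, Lemmas~\ref{lem:zig} and~\ref{lem:quiet} give $\psi(Y)\approx\bar\psi[Y,W_0]$. The proof of \eqref{slide} also works under this conditional law, for $W\supset W_0$. We use it fewer than $R$ times, to enlarge $W_0$ to a window $W_1$ of length $\lceil R^{0.99}\rceil$. With conditional probability $1-o(1)$ we obtain
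\begin{equation}\label{grow}
|\psi(Y)-\bar\psi[Y,W_1]|\le L^{-1/11}.
\end{equation}
So the expected number of seeds for which \eqref{grow} fails is of smaller order than the expected number of seeds.

\step{Step 3: Resampling.}
Let $\Lambda_j=\Lambda+j(l+3)$ for $1\le j\le j_*=\lfloor D/(l+3)\rfloor$. Let $Y_0=Y$. Obtain $Y_j$ from $Y_{j-1}$ by resampling the content of $\Lambda_j$, conditionally on its totals and on the outside. Each $Y_j$ has law $\mu$, and all of them have the same seeds. Put $Y'=Y_{j_*}$. By Step 2 and Markov's inequality, with probability $1-o(1)$ there is a seed for which \eqref{grow} holds for both $Y$ and $Y'$.

For windows of length $\lceil R^{0.99}\rceil$ we have $M\ge\exp(R^{0.92})$, so $D^3/M\to0$. With probability $1-o(1)$, therefore, \eqref{slide} and its mirror image hold for all such windows in $[-3D,3D]$, all types and all $Y_j$.

On these events, start from $W_1$ and slide the window to the right. When it first contains $\Lambda_j$, switch from $Y_{j-1}$ to $Y_j$. This does not change $\bar\psi$, because the exterior, the totals and the type stay the same. After the last switch, slide the window back to $W_1$ in the configuration $Y'$. Since $D=L^{o(1)}$, we conclude that
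\begin{equation}\label{final}
|\psi(Y)-\psi(Y')|\le L^{-1/12}\quad\text{with probability }1-o(1).
\end{equation}

\step{Step 4: End of the proof.}
Let $\bar h=j_*^{-1}\sum_jh_{j(l+3)}$. The intervals $\Lambda_j$ are at distance at least $3$ from each other, so $\E[\bar h(Y)\mid Y']=0$. Also $\|\bar h\|_{L^4}\le CD^{-1/2}$ by (A2). H\"older's inequality and \eqref{final} give
\[
|\E[\psi\bar h]|=\big|\E[(\psi(Y)-\psi(Y'))\,\bar h(Y)]\big|\le CL^{-1/12}+o(1)\,D^{-1/2}\|\psi\| ,
\]
and the same bound holds for the complex conjugate of $h$.

We now restore the centre $y$. The last bound is uniform over all $y$ with $\mathcal E_y\le L^{-1/2}$. By Lemma~\ref{lem:loc} the other $y$ form a fraction $o(1)$ of $\T_L$, and for them we use the bound $CD^{-1/2}\|\psi_y\|$. By \eqref{block} and the Cauchy--Schwarz inequality,
\[
|\langle F,\cX(\bar h)\rangle|\le\frac1L\int|\langle\psi_y,\bar h_y\rangle|\,\dd y\longrightarrow0 .
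\]
Since $\cX(\bar h)=(1+O(D/L))\,\cX(h)$, Theorem~\ref{thm:rigid} follows. \qed

\section*{Appendix}

We collect the known results used above. The first two are standard properties of the hard-core gas at small activity \cite[Chapter 4]{Ruelle}. They hold uniformly in $L$ and in the boundary conditions.

\medskip\noindent\textbf{(A1) Comparison with the ideal gas.}
For a position-dependent activity $z(x)\le z$, the correlation functions are bounded by the products of the activities, and the velocities are independent standard Gaussian vectors. Adding a region multiplies the partition function by a factor between $1$ and the exponential of the integral of the activity over that region. In particular, given the outside, an interval of length $b$ is empty with probability at least $e^{-z|\Omega|b}$. Also, if $W\subset W'$ are intervals, with $W$ possibly empty, the restriction of $\mu_W$ to the complement of $W'$ is at most $C\mu_{W'}$.

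\medskip\noindent\textbf{(A2) Mixing in space.}
By the convergence of the Mayer expansion, events $E,E'$ in two intervals at distance $r\ge2$ satisfy
\[
|\mu(E\cap E')-\mu(E)\mu(E')|\le Ce^{-cr}\mu(E)\mu(E').
\]
Sums of translates of bounded local functions and of the conserved densities obey the usual central limit theorem, fourth moment bound and exponential large deviation bound. For $g$ of range $r$,
\begin{equation}\label{cov}
\|\cX(g)\|^2\le C(1+r)\Var(g).
\end{equation}
The variance of a sum of functions of disjoint intervals of length at least one is at most $C$ times the sum of their variances. By duality, for $G$ of mean zero and $1\le b\le L/4$,
\begin{equation}\label{bessel}
\frac1L\int_{\T_L}\big\|\E\big[G\mid\text{configuration in }[y-b,y+b]\big]\big\|^2\dd y\le\frac{Cb}L\|G\|^2 .
\end{equation}

\medskip\noindent\textbf{(A3) Mixing of the transverse billiard} \cite{BDL}\textbf{.}
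Let $\phi_t$ be the unit speed billiard flow of a Sinai table of finite horizon, with normalized Liouville measure. There are $c,C>0$ such that, for all $C^2$-functions $f,g$ compactly supported in the interior of the phase space,
\[
\Big|\int(f\circ\phi_t)\,g-\int f\int g\Big|\le Ce^{-c|t|}\|f\|_{C^2}\|g\|_{C^2}.
\]

\end{document}
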